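\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Pic}{Pic}
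\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}

\title[The log MMP for compact complex $3$-folds]{The log minimal model program for compact complex $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We run the log minimal model program for $\Q$-factorial dlt pairs $(X,B)$ with $K_X+B$ pseudo-effective on an arbitrary compact complex $3$-fold. It ends either with a minimal model or with a model containing an effective $1$-cycle homologous to zero. The second outcome does occur. It can be avoided as soon as one surface, the uniruled part of the negative part of $K_X+B$, satisfies a numerical form of projectivity. We also prove a contraction theorem which involves no metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal model program (MMP) simplifies a variety by contracting or flipping the curves on which the canonical class is negative. For compact K\"ahler $3$-folds it is due to H\"oring and Peternell in the terminal case \cite{HP16,HP15}, and to Das and Hacon for $\Q$-factorial dlt pairs \cite{DH25}; see also \cite{CHP16,DO24,DH23}. The restriction on the dimension has recently been lifted. Hacon and Xie proved the transcendental base point free theorem and the MMP with big boundary \cite{HX26}, and termination with scaling was obtained by Hacon and Wang \cite{HW26} and by Hu and Liu \cite{HL26}. For arbitrary sequences of flips on K\"ahler $4$-folds, see \cite{OAI26}.

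In this theory a K\"ahler class is used twice. It produces an extremal ray, and it produces the supporting class by means of which the ray is contracted. Non-K\"ahler varieties have been studied from this point of view mainly when they are Moishezon or in Fujiki's class $\mathcal C$. There the failure of projectivity, or of the K\"ahler condition, is related to curves and positive currents homologous to zero \cite{Pet86,Kol91,VP21,HLX26}.

Here we treat all compact complex $3$-folds with pseudo-effective log canonical class. We show that contractions exist without any metric hypothesis, and that an effective $1$-cycle homologous to zero is the only obstruction to finding one.

Let $N(K_X+B)$ be the negative part of Boucksom's divisorial Zariski decomposition \cite{Bou04}. We write $D(X,B)$ for the union of its uniruled components. We call $(X,B)$ \emph{minimal} if $(K_X+B)\cdot T\geq 0$ for every closed positive current $T$ of bidimension $(1,1)$, in particular for every curve. For K\"ahler $X$ this means that $K_X+B$ is nef.

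\begin{theorem}\label{t-main}
Let $X$ be a $\Q$-factorial compact complex $3$-fold and $(X,B)$ a dlt pair with $K_X+B$ pseudo-effective. Then every sequence of $(K_X+B)$-flips and divisorial contractions is finite. If
\[X=X_0\bir X_1\bir\cdots\bir X_n\]
is such a sequence which cannot be continued, then either
\begin{enumerate}
\item $(X_n,B_n)$ is minimal, or
\item $D(X_n,B_n)$ contains a non-zero effective $1$-cycle whose class in the group $H_2(D(X_n,B_n),\R)$ is zero.
\end{enumerate}
\end{theorem}

One would like to omit (2), but this is not possible even when $X$ is smooth and $B=0$; see Example \ref{e-hironaka}. However, (2) can be avoided under a hypothesis on the surface $D=D(X,B)$ alone.

For a surface $S$ we denote by $\nu:\hat S\to S$ the minimal resolution of its normalization, and $\vol(C)$ is the volume of a curve for some fixed Hermitian metric. We say that $D$ is \emph{numerically projective} if there are a constant $c>0$ and a linear function $h$ on the $1$-cycles of $D$ with the following two properties: $h\cdot C\geq c\vol(C)$ for all curves $C\subset D$, and $h\circ\nu_*$ respects numerical equivalence on $\hat S$ for each component $S$ of $D$.

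\begin{theorem}\label{t-main2}
In the situation of Theorem \ref{t-main}, assume that $D(X,B)$ is numerically projective. Then there is a finite sequence of $(K_X+B)$-flips and divisorial contractions $X\bir X_n$ such that $(X_n,B_n)$ is minimal.
\end{theorem}

\begin{corollary}\label{c-main}
The conclusion of Theorem \ref{t-main2} holds in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $D(X,B)$ is empty, projective or K\"ahler.
\item $X$ has a Hermitian metric $\omega$ with $\ddb\omega\geq 0$ or with $\ddb\omega\leq 0$.
\item $X$ is smooth and no non-zero $d$-exact positive current of bidimension $(1,1)$ is supported on $D(X,B)$.
\end{enumerate}
\end{corollary}

For K\"ahler $X$ this is \cite[Theorem 1.1]{DH25}. We allow more contractions than are used there, and we do not claim that our steps preserve the K\"ahler condition.

In the absence of a K\"ahler class, the cone of curves need not be strictly convex. We use the following substitute for an extremal ray.

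\begin{definition}\label{d-family}
Let $(X,B)$ be as in Theorem \ref{t-main} and let $\mcR$ be a non-empty set of curves in $X$. For a surface $S\subset X$, let $\mcR_S$ be the set of curves on $\hat S$ which are mapped to a point or onto a member of $\mcR$. We call $\mcR$ an \emph{extremal family} if
\begin{enumerate}[label=(\roman*)]
\item its members are $(K_X+B)$-negative and are proportional as linear forms on $\Pic(X)$,
\item all but finitely many of them lie in $D(X,B)$, and
\item for each component $S$ of $D(X,B)$, if one of two numerically equivalent effective $\R$-divisors on $\hat S$ is supported on $\mcR_S$, then so is the other.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t-cont}
Let $(X,B)$ be as in Theorem \ref{t-main}. A set of curves is an extremal family if and only if it is the set of curves contracted by a $(K_X+B)$-flipping or divisorial contraction.
\end{theorem}

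Several ideas in the proofs come from the K\"ahler case. The use of adjunction on the components of $N(K_X+B)$ is due to \cite{HP16}. The contraction of a divisor by an auxiliary MMP on a log resolution follows the strategy of \cite[Theorem 3.1]{DH25}. The gluing of plurisubharmonic (psh) functions along a stratification is modeled on \cite{CT15}.

We leave one question open. We do not know whether every pair as in Theorem \ref{t-main} has a minimal model, possibly obtained by a bimeromorphic map which is not an MMP. We also make no claim when $K_X+B$ is not pseudo-effective. In that case Mori fiber spaces need not exist: a diagonal Hopf $3$-fold has no rational curves, although its canonical class is not pseudo-effective.

Section 2 contains termination of flips, facts on pseudo-effective line bundles, and two analytic contraction criteria. In Section 3 we prove a cone theorem on numerically projective subspaces. Theorem \ref{t-cont} is proved in Section 4. The remaining results and two examples are in Section 5.

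\section{Preliminaries}

We follow \cite{KM98} and \cite[\S 2]{DH25} for pairs and their singularities. Boundaries have rational coefficients, and a normal variety is $\Q$-factorial if its canonical sheaf and all its Weil divisors are $\Q$-Cartier. \emph{Curves} and \emph{surfaces} in a complex space are compact, reduced and irreducible. On each compact space we fix a Hermitian metric $\omega$ and set $\vol(C)=\int_C\omega$. The choice does not matter.

A \emph{resolution} $\pi:W\to Y$ of a compact variety is always obtained by blow ups. Thus there is an effective divisor $E$ such that $-E$ is $\pi$-ample. If $Y$ is normal, we take $\Supp E=\Ex(\pi)$. For a suitable metric on $\OO_W(E)$ and $0<\delta\ll1$, the function $\psi=\delta\log|s_E|^2$ satisfies
\begin{equation}\label{e-psi}
\pi^*\omega+\ddb\psi=\omega_W\quad\text{on }W\setminus E,
\end{equation}
where $\omega_W$ is a Hermitian metric on $W$.

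A surface $S$ is \emph{uniruled} if $\hat S$ is bimeromorphic to a ruled surface, and then $\hat S$ is projective. Otherwise $K_{\hat S}$ is the sum of an effective divisor and a line bundle of non-negative degree on all curves \cite{BHPV04}.

We call a set of curves on a smooth compact surface \emph{negative definite} if it is finite with negative definite intersection matrix. This holds whenever some effective divisor has negative degree on each of the curves. On a projective surface, a set of curves which is not negative definite supports a non-zero nef effective divisor, by the Zariski decomposition.

\subsection{Flips and divisorial contractions}
Let $(X,B)$ be a $\Q$-factorial compact dlt pair of dimension $3$. Consider a projective bimeromorphic morphism $f:X\to Z$ to a normal variety, not an isomorphism, such that $-(K_X+B)$ is $f$-ample and the contracted curves are proportional on $\Pic(X)$. It is a \emph{flipping contraction} if it is small, and a \emph{divisorial contraction} otherwise.

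The following facts are part of the MMP for projective morphisms of analytic spaces \cite{Nak87,Sho92,Fuj22,DHP24}. A line bundle of degree zero on the contracted curves descends to $Z$. In the divisorial case $\Ex(f)$ is a prime divisor, and we set $X^+=Z$. In the flipping case the flip $X^+$ exists. In both cases $f^+:X^+\to Z$ is projective, $(X^+,B^+)$ is $\Q$-factorial and dlt, and discrepancies do not decrease.

The next result is Kawamata's \cite{Kaw92}. It is stated for K\"ahler $3$-folds in \cite{DO24} and for the class $\mathcal C$ in \cite{DH23}. We go through the argument to show that neither hypothesis is needed.

\begin{theorem}\label{t-term}
A $\Q$-factorial compact dlt pair $(X,B)$ of dimension $3$ admits no infinite sequence of flips.
\end{theorem}

\begin{proof}
In a chain $S_1\to S_2\to\cdots$ of bimeromorphic morphisms of normal compact surfaces, all but finitely many maps are isomorphisms. Indeed, the contracted curves on $\hat S_1$ are linearly independent in $H^2(\hat S_1,\R)$. In dimension $3$, special termination \cite[Theorem 4.2.1]{Fuj07} and termination for terminal pairs \cite[Theorem 6.17]{KM98} are proved by counting divisors of small discrepancy and applying this fact to the normalized components of the boundary. So both hold here. By the first, we may replace $B$ by its fractional part and assume that $(X,B)$ is klt.

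\begin{claim}\label{c-index}
Suppose that a $\Q$-factorial compact klt $3$-fold pair $(X,B)$ has $e$ exceptional divisors of discrepancy $\leq0$, and none with discrepancy in $(-1,-1+\delta)\cup(0,\delta)$. Then the Cartier indices of $K_X$ and of all Weil divisors divide an integer $q(e,\delta)$.
\end{claim}

\begin{proof}
If $e=0$, then $X$ is terminal. Over a point of index $r>1$ there is a divisor of discrepancy $1/r$ \cite{Kaw93}, so $r\leq1/\delta$. The index of a $\Q$-Cartier Weil divisor at this point divides $r$ \cite[Corollary 5.2]{Kaw88}.

If $e>0$, the relative MMP with scaling \cite[Theorem 1.4]{DHP24} gives a crepant morphism $f:(Y,B_Y)\to(X,B)$ extracting exactly one divisor $E$ of discrepancy $\leq0$, with $Y$ being $\Q$-factorial and $-E$ being $f$-ample. Let $a\geq\delta$ be the log discrepancy of $E$ and let $q=q(e-1,\delta)$. By adjunction, $aE|_{\hat E}$ is numerically equivalent over $f(E)$ to $K_{\hat E}$ plus an effective divisor. So $\hat E$ is covered by contracted curves $C$ with $-K_{\hat E}\cdot C\leq3$, and $0<-E\cdot C\leq3/\delta$.

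Write $f^*G=G_Y+sE$, where $G$ is $K_X$ or a Weil divisor. Then $s=(qG_Y\cdot C)/(-qE\cdot C)$ has denominator at most $3q/\delta$. Hence a bounded multiple of $f^*G$ is Cartier. It descends to $X$, because $f$ is $(K_Y+B_Y+\ve E)$-negative.
\end{proof}

Suppose that $X_i\to Z_i\leftarrow X_{i+1}$ is an infinite sequence of flips. After truncating it, the finite set of exceptional divisors of discrepancy $\leq0$ does not depend on $i$. Claim \ref{c-index} then applies to all $X_i$ with the same $e$ and $\delta$. So the discrepancies of these divisors have bounded denominators, and we may assume that they are constant.

Take a $\Q$-factorial terminalization of $(X_0,B_0)$ and run its MMP with scaling over $Z_0$. This MMP has at least one step, contracts no divisor, and ends with a terminalization of $(X_1,B_1)$. Repeating, we obtain an infinite sequence of flips of terminal pairs, which is impossible.
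\end{proof}

\subsection{Pseudo-effective line bundles}
A $\Q$-line bundle $L$ on a normal compact variety $X$ is \emph{pseudo-effective} if it has a singular metric with psh weights. For a resolution $\pi:W\to X$ we set $N(L)=\pi_*N(\pi^*L)$.

We recall three results valid on any compact complex manifold $W$, for a pseudo-effective class $\alpha$ \cite{Bou04,Dem92}.
\begin{itemize}
\item $N(\alpha)$ is an effective $\R$-divisor. A prime divisor $S$ is not a component of it if and only if, for every $\ve>0$, the class $\alpha$ contains a current $\geq-\ve\omega_W$ with generic Lelong number zero along $S$.
\item The restriction of $\alpha-N(\alpha)$ to any prime divisor is pseudo-effective.
\item For every $\ve>0$, the class $\alpha$ contains a current $\geq-\ve\omega_W$ whose potential is smooth outside a proper analytic subset and tends to $-\infty$ along it (Demailly's regularization).
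\end{itemize}

\begin{lemma}\label{l-N}
Let $\phi:X\bir X^+$ be a $(K_X+B)$-flip or divisorial contraction. If $K_X+B$ is pseudo-effective, then so is $K_{X^+}+B^+$, and $D(X^+,B^+)\subset\phi_*D(X,B)$.
\end{lemma}

\begin{proof}
The map $\phi^{-1}$ is an open embedding outside a subset of codimension $2$, and quasi-psh functions on a normal space extend across such a subset. This gives pseudo-effectivity.

Let $W$ be a resolution of $X^+$ dominating a resolution of $X$. Take a metric on the pullback of $K_X+B$ with curvature $\geq-\ve\omega_W$. By \eqref{e-psi}, adding $\ve\psi$ to its weights gives a metric on $K_{X^+}+B^+$ with curvature $\geq-\ve\omega$. The Lelong numbers along the divisors of $X^+$ are unchanged, and the inclusion follows.
\end{proof}

For a surface $S$ in a $\Q$-factorial $3$-fold $X$, adjunction gives
\begin{equation}\label{e-adj}
\nu^*(K_X+S)=K_{\hat S}+\Delta_S,\qquad\Delta_S\geq0.
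\end{equation}
A curve of $\hat S$ has coefficient at least $1$ in $\Delta_S$ if it dominates a curve along which $S$ has several branches. These are local statements; see \cite[\S 2B]{CHP16} and \cite[\S 4.1]{Kol13}.

\begin{lemma}\label{l-surf}
Let $(X,B)$ be as in Theorem \ref{t-main}, let $L=K_X+B$, and let $S\subset X$ be a surface.
\begin{enumerate}
\item $\nu^*(L-mS)$ is pseudo-effective for some $m\geq0$, and $\nu^*L=aK_{\hat S}+P$ with $a\geq0$ and $P$ pseudo-effective.
\item If $S\not\subset D(X,B)$, the set of curves on $\hat S$ which are $\nu$-exceptional or $\nu^*L$-negative is negative definite.
\item If $\hat S$ is projective and $H\in N^1(\hat S)$ is big, there are finitely many curves $C_j$ such that $\NE(\hat S)=\NE(\hat S)_{\nu^*L+H\geq0}+\sum\R^+[C_j]$.
\end{enumerate}
Statement (3) also holds, without pseudo-effectivity, if $S\subset\lfloor B\rfloor$.
\end{lemma}

\begin{proof}
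(1) We restrict classes on a resolution where the strict transform of $S$ is smooth. If $S\not\subset N(L)$, then $\nu^*L$ is pseudo-effective and we take $m=a=0$.

Otherwise let $m>0$ be the generic Lelong number along $S$ of a positive curvature current $T$ of $L$. The current $T-m[S]$ is positive with Lelong number zero along $S$, so $\nu^*(L-mS)$ is pseudo-effective. With $b=\mult_SB$ and $\mu=(1-b)/m$ we have
\[(1+\mu)L=K_X+S+(B-bS)+\mu(L-mS),\]
and we conclude by \eqref{e-adj}.

(2) Either $a=0$ or $S$ is not uniruled. Using the decomposition of $P$, we can write $\nu^*L=E+Q$, where $E\geq0$ and $Q$ is non-negative on curves. So $E$ is negative on the $\nu^*L$-negative curves, which are therefore finitely many, and it is non-positive on the exceptional curves. Now add to $E$ a small effective exceptional divisor which is negative on the exceptional curves.

(3) We have $\nu^*L+H\equiv aK_{\hat S}+A+E$ with $A$ ample and $E\geq0$. If $S\subset\lfloor B\rfloor$, this follows directly from \eqref{e-adj}. An extremal ray on which this class is negative is either spanned by a component of $E$, or is one of the finitely many $(aK_{\hat S}+A)$-negative rays given by Mori's cone theorem.
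\end{proof}

\begin{lemma}\label{l-iso}
Let $S$ be a smooth projective uniruled surface and $M\not\equiv0$ a nef $\Q$-divisor with $M^2=0$ and $K_S\cdot M\leq0$. Then $M$ is numerically equivalent to an effective $\Q$-divisor. If $K_S\cdot M<0$, then $M$ is numerically a multiple of a fiber of a fibration of $S$ over a curve.
\end{lemma}

\begin{proof}
This is well known. We may assume that $M$ is integral, and we have $h^2(mM)=0$ for $m\geq0$. If $K_S\cdot M<0$, then $h^0(mM)\geq2$ for $m\gg0$. By the Hodge index theorem the moving part of $|mM|$ is proportional to $M$, so it defines the fibration.

Let $K_S\cdot M=0$, so that $\chi(M)=1-q$ with $q=h^1(\OO_S)$. If $q=0$ we are done. Otherwise let $g:S\to T$ be the ruling, and let $d$ be the degree of $M$ on its fibers. We may assume that $d>0$.

Write $M=\sigma^*M_0-\sum m_iE_i$, where $\sigma:S\to S_0$ is a relatively minimal model and the $E_i$ are the total transforms of the exceptional curves. Then $0\leq m_i\leq d$ and $M_0^2=\sum m_i^2$. As $K_{S_0/T}\cdot M_0=-M_0^2/d$, we get $K_{S/T}\cdot M=\sum m_i(1-m_i/d)\geq0$. Hence $q=1$.

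Then $g_*\OO_S(M)$ is a non-zero vector bundle of non-negative degree on an elliptic curve. By \cite{Ati57} it has a section after a twist by a line bundle of degree zero.
\end{proof}

\subsection{Contraction criteria}
A finite union of curves $\Gamma$ in a reduced complex space $Y$ is \emph{exceptional} if there is a proper morphism $Y\to Z$ which contracts the connected components of $\Gamma$ to points and is an isomorphism elsewhere.

Let $\Sigma\subset Y$ be an analytic subset. A \emph{barrier for $\Sigma$ near $\Gamma$} is a continuous function $\varphi:U\to[-\infty,\infty)$ on a neighborhood $U$ of $\Gamma$, equal to $-\infty$ exactly on $\Sigma\cap U$, and smooth and strictly psh elsewhere.

We use two classical theorems. A smooth strictly psh function on an analytic subset extends to such a function on a neighborhood \cite{Ric68}. A complex space with a continuous exhaustion which is strictly psh outside a compact set is a proper modification of a Stein space at finitely many points \cite{Nar62}. The construction in \cite{Ric68} also shows that a line bundle which is ample on a compact analytic subset has a metric of positive curvature on a neighborhood of it.

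\begin{lemma}\label{l-glue}
If $\Gamma\subset\Sigma\subset Y$, $\Gamma$ is exceptional in $\Sigma$, and $\Sigma$ has a barrier $\varphi$ near $\Gamma$, then $\Gamma$ is exceptional in $Y$.
\end{lemma}

\begin{proof}
Pulling back from the contraction of $\Gamma$ in $\Sigma$, we obtain a smooth function $u\geq0$ on a neighborhood of $\Gamma$ in $\Sigma$ which vanishes exactly on $\Gamma$ and is strictly psh elsewhere. After rescaling, $\{u\leq1\}$ is a compact subset of the domain of $\varphi$. Extend $u$ to a neighborhood of $\{u\le1\}$ in $Y$, keeping it strictly psh near $\Sigma\cap\{1/2\leq u\leq1\}$. Choose a small relatively compact open set $U\supset\Sigma\cap\{u\leq1\}$ with $u>1$ on $\Sigma\cap\partial U$.

For $M\gg0$ the closure of
\[\Omega=\{y\in U:\ \varphi(y)<-M,\ u(y)<1\}\]
does not meet $\partial U$, and $u$ is strictly psh on $\Omega\cap\{u>1/2\}$. Thus
\[\max\{(-M-\varphi)^{-1},(1-u)^{-1}\}\]
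is an exhaustion of $\Omega$ which is strictly psh where it exceeds $2$. So $\Omega$ is a modification of a Stein space at finitely many points.

By the maximum principle for $\varphi$, a compact subvariety of $\Omega$ of positive dimension lies in $\Sigma$. By the maximum principle for $u$, it lies in $\Gamma$.
\end{proof}

\begin{proposition}\label{p-small}
Let $X$ be a normal $3$-fold, $\Sigma\subset X$ a compact analytic subset of dimension at most $2$, and $\Gamma\subset\Sigma$ a finite union of curves. Assume that $\Sigma$ has a barrier near $\Gamma$, and that for every surface $S\subset\Sigma$ the set of curves of $\hat S$ mapping into $\Gamma$ is negative definite. Then $\Gamma$ is exceptional in $X$.
\end{proposition}

\begin{proof}
Let $\Sigma_1$ be the union of $\Gamma$, the singular locus of $\Sigma$, and the components of $\Sigma$ of dimension at most $1$. As $\dim\Sigma_1\leq1$, $\Gamma$ is exceptional in $\Sigma_1$.

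For each surface $S\subset\Sigma$, Grauert's criterion \cite{Gra62} gives a proper morphism from a neighborhood of $\nu^{-1}(\Gamma)$ to a Stein space, which is an isomorphism outside $\nu^{-1}(\Gamma)$. On this Stein space take a smooth strictly psh function $v$ and, after shrinking, finitely many holomorphic functions $f_i$ cutting out the image of $\nu^{-1}(\Sigma_1)$. The functions $v+\log\sum|f_i|^2$ define a barrier for $\Sigma_1\subset\Sigma$ near $\Gamma$. Now apply Lemma \ref{l-glue} to $\Sigma_1\subset\Sigma$, and then to $\Sigma\subset X$.
\end{proof}

The next lemma is \cite[Theorem 1.1]{DH23} for K\"ahler $X$. We include a proof.

\begin{lemma}\label{l-plt}
Let $(X,S+\Delta)$ be a $\Q$-factorial compact plt pair with $\lfloor S+\Delta\rfloor=S$ irreducible. Let $g:S\to T$ be a morphism with $g_*\OO_S=\OO_T$ such that $-S|_S$ and $-(K_X+S+\Delta)|_S$ are $g$-ample. Then there is a bimeromorphic morphism $f:X\to Z$ to a normal variety which is an isomorphism outside $S$ and whose fibers in $S$ are those of $g$.
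\end{lemma}

\begin{proof}
On a log resolution $\pi:W\to X$ write $K_W+S'+\Delta_W=\pi^*(K_X+S+\Delta)$. For $j\geq0$ set $D_j=\lceil-\Delta_W-j\pi^*S\rceil$. Then
\[\pi_*\OO_W(D_j)=\OO_X(-jS),\qquad\pi_*\OO_W(D_j-S')=\OO_X(-(j+1)S).\]
Moreover $D_j-K_W-S'$ is the sum of $\pi^*(-(K_X+S+\Delta)-jS)$ and a simple normal crossing divisor with coefficients in $[0,1)$ which does not contain $S'$. Relative Kawamata--Viehweg vanishing \cite[Theorem 3.7]{Nak87} gives
\[R^1\pi_*\OO_W(D_j-S')=0,\qquad R^1(g\circ\pi)_*\OO_{S'}(D_j)=0.\]
Hence $\mathcal G_j:=\OO_X(-jS)/\OO_X(-(j+1)S)$ equals $\pi_*\OO_{S'}(D_j)$, and $R^1g_*\mathcal G_j=0$.

Let $A=mS$ be Cartier. It follows that $g_*\OO_A\to\OO_T$ is surjective, so $g$ extends to a morphism of complex spaces $A\to(T,g_*\OO_A)$. It also follows that $R^1g_*\OO_A(-jA)=0$ for all $j>0$, and $\OO_A(-A)$ is relatively ample. Under these two conditions a proper morphism on an effective Cartier divisor extends to a blowing down of the ambient space \cite[Theorem 2]{Fuj75}. We let $f$ be its Stein factorization.
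\end{proof}

\section{The cone theorem on numerically projective subspaces}

In this section $Y$ is a compact reduced complex space of dimension at most $2$ whose components are Moishezon. Let $N_1(Y)$ be the space of real $1$-cycles on $Y$ modulo the span of the cycles $\nu_*Z$, where $S\subset Y$ is a surface and $Z$ is numerically trivial on $\hat S$. This space is finite dimensional and covariant in $Y$, and it maps to $H_2(Y,\R)$. Line bundles define elements of its dual $N^1(Y)$. We denote by $\NE(Y)$ the closed cone generated by the curves.

A class $h\in N^1(Y)$ is \emph{nef} if it is non-negative on curves. It is a \emph{polarization} if $h\cdot C\geq c\vol(C)$ for some $c>0$ and all curves $C$. Thus $Y$ is numerically projective when it has a polarization. This property passes to analytic subsets.

\begin{lemma}\label{l-pol}
Let $h$ be a polarization on $Y$.
\begin{enumerate}
\item If $f:Y'\to Y$ is a projective morphism of such spaces and $A$ is $f$-ample, then $f^*h+\ve A$ is a polarization for $0<\ve\ll1$.
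\item $\nu^*h$ is nef and big for every surface $S\subset Y$, and $h$ is positive on $\NE(Y)\setminus\{0\}$.
\item If $h$ is the class of a $\Q$-line bundle, then this bundle is ample.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a metric on $A$, with curvature $\Theta$, such that $f^*\omega+\ve\Theta$ is a Hermitian metric for $0<\ve\ll1$. This proves (1).

In particular $\nu^*h-E$ is ample for some effective exceptional $\R$-divisor $E$ on $\hat S$. So $\nu^*h$ is big, and $h\cdot\nu_*C\geq(\nu^*h-E)\cdot C\geq c\|[C]\|$ for every non-exceptional curve $C$. This proves (2). Statement (3) follows from (2) and the Nakai--Moishezon criterion for Moishezon spaces \cite{Moi66}.
\end{proof}

\begin{theorem}\label{t-cone}
Let $(X,B)$ be a $\Q$-factorial compact dlt pair of dimension $3$, let $L=K_X+B$, and let $Y\subset X$ be numerically projective. Assume that $L$ is pseudo-effective, or that every surface in $Y$ lies in $\lfloor B\rfloor$. Let $\alpha\in N^1(Y)$ be nef, and suppose that some curve $C\subset Y$ satisfies $\alpha\cdot C=0$ and $L\cdot C<0$. Then:
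\begin{enumerate}
\item There is an $L$-negative extremal ray $R\subset\alpha^\perp$ of $\NE(Y)$ spanned by a curve, and a nef class $\beta$ with $\NE(Y)\cap\beta^\perp=R$.
\item If $S\subset Y$ is a surface such that the set of curves $C'\subset\hat S$ with $[\nu_*C']\in R$ is negative definite, then $\nu^*\beta$ is big.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a polarization $h$ with $(L+h)\cdot C<0$. Applying Lemma \ref{l-surf}(3) to each surface in $Y$, we find finitely many curves $\Gamma_j$ with
\[\NE(Y)=\NE(Y)_{L+h\geq0}+\sum\R^+[\Gamma_j].\]
This cone is strictly convex by Lemma \ref{l-pol}. Its face cut out by $\alpha$ has an $(L+h)$-negative extremal ray $R$, which must be spanned by some $\Gamma_j$. The first summand and the $\Gamma_j$ outside $R$ generate a closed cone meeting $R$ only at $0$. Separation gives $\beta$.

Suppose that $\nu^*\beta$ is not big. Then $\nu^*\beta\cdot M=0$ for some non-zero nef class $M$ on $\hat S$. By Lemma \ref{l-surf}(3), $M=Z+\sum r_jC_j$, where $r_j>0$ and $Z$ is pseudo-effective with $\nu^*(L+h)\cdot Z\geq0$. All these terms map into $R$, so $\nu_*Z=0$ and $\nu^*h\cdot Z=0$. By the Hodge index theorem the positive part of $Z$ vanishes, and $Z$ is a sum of exceptional curves. Thus $M$ is supported on a negative definite set, a contradiction.
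\end{proof}

\begin{lemma}\label{l-desc}
Let $f:X\to Z$ be a flipping or divisorial contraction and let $Y\subset X$. In the divisorial case assume that $\Ex(f)\subset Y$. Let $\alpha\in N^1(Y)$ be nef and zero on the contracted curves in $Y$.
\begin{enumerate}
\item We have $\alpha=f^*\alpha_Z$ for a nef class $\alpha_Z\in N^1(f(Y))$.
\item Suppose that $\alpha$ is positive on all other curves of $Y$, and that $\nu^*\alpha$ is big for every surface in $Y$ which is not contracted. Then $Y^+=(f^+)^{-1}(f(Y))$ is numerically projective.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\alpha_Z\cdot f(C)=\alpha\cdot C/\deg(C\to f(C))$. The curve $C$ is determined by its image, unless this image is $f(E)$ for an exceptional divisor $E$. In that case $\alpha|_{\hat E}$ is proportional to a fiber by the Hodge index theorem, so the ratio does not depend on $C$.

Every surface in $f(Y)$ is the bimeromorphic image of a surface in $Y$. Passing to a common resolution of the two, we see that $\alpha_Z$ respects numerical equivalence. This proves (1).

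For (2), write each big class $\nu^*\alpha$ as the sum of an ample class and an effective divisor. We obtain $\alpha_Z\cdot C\geq c\vol(C)$ for all but finitely many curves $C\subset f(Y)$, and $\alpha_Z$ is positive on the remaining ones. So $\alpha_Z$ is a polarization, and Lemma \ref{l-pol}(1) applies to $Y^+\to f(Y)$.
\end{proof}

\section{Existence of flipping and divisorial contractions}

In this section we prove Theorem \ref{t-cont}. An extremal family is either finite, or consists of all the curves in a surface $S$, or comes from a ruling of $S$. In the first case a positive current in $K_X+B$ provides a barrier. The second case follows from Grauert's criterion. In the third case we run an MMP on a log resolution, as in \cite{DH25}. The point is that this MMP takes place inside a numerically projective subspace, so that it needs no positive class on the $3$-fold.

\begin{proof}[Proof of Theorem \ref{t-cont}]
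Set $L=K_X+B$ and $D=D(X,B)$.

First let $\mcR$ be the set of curves contracted by a flipping or divisorial contraction. Condition (i) of Definition \ref{d-family} is clear, and (ii) follows from Lemma \ref{l-surf}(2). The set $\mcR_S$ consists of all curves, or of the curves in the fibers of a fibration, or is negative definite. In each case (iii) holds.

Conversely, let $\mcR$ be an extremal family.

\medskip\noindent
\textbf{Case I:} \emph{$\mcR_S$ is negative definite for every component $S$ of $D$.}
Then $\mcR$ is finite. Let $\Gamma$ be the union of its members, let $\pi:W\to X$ be a resolution, and let $E$ be as in \eqref{e-psi}. For $0<\delta\ll1$, the bundle $-\pi^*L-\delta E$ is ample on $\pi^{-1}(\Gamma)$. So near $\pi^{-1}(\Gamma)$ there is a smooth metric on $\pi^*L+\delta E$ with curvature $\leq-2\ve\omega_W$, for some $\ve>0$.

Demailly's regularization gives a second, singular metric on the same bundle, with curvature $T+\delta[E]$ and $T\geq-\ve\omega_W$. The difference of the two weights is a strictly psh function. Its poles lie exactly along a proper analytic subset $\Sigma_W\subset W$ containing $\Ex(\pi)$. It descends to a barrier for $\Sigma=\pi(\Sigma_W)$ near $\Gamma$, and $\Gamma\subset\Sigma$ by the maximum principle.

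By Lemma \ref{l-surf}(2) and our assumption, $\mcR_S$ is negative definite for every surface $S\subset X$. So $\Gamma$ is exceptional by Proposition \ref{p-small}. As $-L$ is ample on $\Gamma$, its contraction is a flipping contraction.

\medskip
From now on suppose that, for some component $S$ of $D$, the set $\mcR_S$ supports a non-zero nef effective divisor $M$. Then $\nu^*L\cdot M<0$. By Lemma \ref{l-surf}(1), we have $a>0$, $K_{\hat S}\cdot M<0$ and $\nu^*S\cdot M<0$. By proportionality there is a rational number $c>0$ such that
\[L\cdot C=c\,S\cdot C<0\qquad\text{for all }C\in\mcR.\]
In particular all members of $\mcR$ lie in $S$.

If $\mcR_S$ supports a big divisor, then it contains all curves of $\hat S$ by condition (iii). Otherwise $M^2=0$, and by Lemma \ref{l-iso} and condition (iii), $\mcR_S$ is the set of curves in the fibers of a fibration $\hat S\to T$.

\medskip\noindent
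\textbf{Case II:} \emph{$\mcR_S$ contains all curves of $\hat S$.}
The class $H=-\nu^*L$ is nef and vanishes only on the exceptional curves. Suppose that $H^2=0$. Then $aK_{\hat S}\cdot H=-P\cdot H\leq0$, so $H$ is numerically equivalent to an effective divisor by Lemma \ref{l-iso}. This divisor is $H$-trivial, hence exceptional, which is absurd.

So $H^2>0$, and $-L|_S$ and $-S|_S$ are ample by the Nakai--Moishezon criterion. By \cite{Gra62}, $S$ can be contracted to a point. This is the required divisorial contraction.

\medskip\noindent
\textbf{Case III:} \emph{$\mcR_S$ is the set of curves in the fibers of $\hat S\to T$.}
Let $\ell$ be a general fiber. We will not use pseudo-effectivity again. So we may replace $B$ by $(1-\ve)B$, changing $c$ accordingly, and assume that $(X,B)$ is klt. Let $b=\mult_SB$.

\begin{claim}\label{c-alpha}
There is a nef class $\alpha\in N^1(S)$ with $\nu^*\alpha=[\ell]$. The $\alpha$-trivial curves are the members of $\mcR$, and $t\alpha-S$ is a polarization on $S$ for $t\gg0$.
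\end{claim}

\begin{proof}
Since $\nu^*S\cdot\ell<0$, we have
\[(K_{\hat S}+\Delta_S)\cdot\ell=\nu^*\bigl(L+(1-b)S-(B-bS)\bigr)\cdot\ell<0.\]
So $\Delta_S\cdot\ell<2$. By the remark after \eqref{e-adj}, two distinct curves dominating $T$ cannot have the same image in $S$. A curve dominating $T$ is not mapped to a point or onto a member of $\mcR$. Hence $\alpha\cdot\nu_*C=\ell\cdot C$ defines a class $\alpha$, whose trivial curves are the members of $\mcR$.

The exceptional curves lie in fibers, so the fibration descends to the normalization $\tilde S$. The pullback of $-S$ to $\tilde S$ is ample over $T$. Thus $t\alpha-S$ is ample on $\tilde S$ for $t\gg0$, and so it is a polarization on $S$.
\end{proof}

Let $\pi:W_0\to X$ be a log resolution of $(X,B+S)$, and set
\[\Delta_0=\pi_*^{-1}(B+(1-b)S)+\Ex(\pi),\qquad Y=S\cup\pi(\Ex(\pi)).\]
Then $Y_0:=\pi^{-1}(Y)$ equals $\lfloor\Delta_0\rfloor$. Extend $\alpha$ to $Y$ by giving it degree $1$ on the finitely many curves outside $S$, and let $\alpha_0=\pi^*\alpha$.

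By Claim \ref{c-alpha} and Lemma \ref{l-pol}, there is an effective $\Q$-divisor $F_0=\pi^*S+\delta E$ with support $Y_0$ such that
\begin{equation}\label{e-F}
t\alpha_0-F_0\ \text{ is a polarization on }Y_0\quad\text{for }t\gg0.
\end{equation}
Since $(X,B)$ is klt, there is an effective $\Q$-divisor $G_0$ with support $Y_0$ such that $K_{W_0}+\Delta_0-G_0=\pi^*(L-cS)$.

\begin{claim}\label{c-mmp}
There is a sequence $W_0\bir\cdots\bir W_n$ of $(K_{W_0}+\Delta_0)$-flips and divisorial contractions, with numerically projective subspaces $Y_i\subset W_i$ and nef classes $\alpha_i\in N^1(Y_i)$, which has the following properties. Here $\Delta_i$, $F_i$, $G_i$ denote strict transforms.
\begin{enumerate}
\item $W_i\setminus Y_i\cong X\setminus Y$, and the surfaces in $Y_i$ are the components of $\lfloor\Delta_i\rfloor$.
\item $\alpha_0$ and $\alpha_i$ have the same pullback to a common resolution.
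\item $(K_{W_i}+\Delta_i)\cdot C=G_i\cdot C$ for every $\alpha_i$-trivial curve $C\subset Y_i$.
\item $G_n\cdot C\geq0$ for every $\alpha_n$-trivial curve $C\subset Y_n$.
\end{enumerate}
\end{claim}

\begin{proof}
Properties (1)--(3) hold for $i=0$. Assume that they hold for $i$ and that (4) fails on $W_i$. Theorem \ref{t-cone} gives an $\alpha_i$-trivial, $(K_{W_i}+\Delta_i)$-negative extremal ray $R$ of $\NE(Y_i)$ with supporting class $\beta$. By (3), some component $P$ of $\lfloor\Delta_i\rfloor$ is negative on $R$. So $P$ contains all curves with class in $R$.

The pair $(W_i,P+(1-\ve)(\Delta_i-P))$ is plt, and its log canonical class is negative on $R$ for $0<\ve\ll1$. The surface $P$ is klt and Moishezon, hence projective. By the contraction theorem for klt surfaces, the face of $\NE(P)$ cut out by $\beta$ can be contracted. By Lemma \ref{l-plt}, this extends to a flipping or divisorial contraction $f:W_i\to Z_i$, which contracts exactly the curves with class in $R$.

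Let $W_{i+1}=W_i^+$ and $Y_{i+1}=Y_i^+$. By Theorem \ref{t-cone}(2) and Lemma \ref{l-desc}(2) applied to $\beta$, the space $Y_{i+1}$ is numerically projective. By Lemma \ref{l-desc}(1), $\alpha_i$ descends to $f(Y_i)$, and we let $\alpha_{i+1}$ be its pullback. The $\Q$-line bundle $K_{W_i}+\Delta_i-G_i$ descends to $Z_i$, so (3) is preserved.

Each divisorial step contracts a component of $\lfloor\Delta_i\rfloor$. By Theorem \ref{t-term} the process stops.
\end{proof}

Let $p:V\to W_0$ and $q:V\to W_n$ be a common resolution which is an isomorphism over $X\setminus Y$.

\begin{claim}\label{c-zero}
We have $\dim Y_n\leq1$.
\end{claim}

\begin{proof}
Suppose not. Choose the smallest $\lambda>0$ with $\lambda F_n\geq G_n$, and a surface $P\subset Y_n$ which is not a component of $\lambda F_n-G_n$. Every component of $Y_0$ contains infinitely many $\alpha_0$-trivial curves. So we can choose an $\alpha_n$-trivial curve $C\subset P$ lying in no other component of $Y_n$, and such that $p$ and $q$ are isomorphisms over its general point. Let $C_0\subset W_0$ be its transform. By Claim \ref{c-mmp}(4),
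\[\lambda F_n\cdot C\geq G_n\cdot C\geq0.\]

On the other hand, the curves contracted by $q$ are $p^*\alpha_0$-trivial. Hence $-p^*F_0$ is $q$-nef by \eqref{e-F}. By the negativity lemma, the $q$-exceptional divisor $p^*F_0-q^*F_n$ is effective. So $F_n\cdot C\leq F_0\cdot C_0<0$, again by \eqref{e-F}. This is a contradiction.
\end{proof}

Let $\Gamma$ be the union of the $\alpha_n$-trivial curves in $Y_n$, and let $A=p(q^{-1}(\Gamma))$. All curves in $A$ are $\alpha_0$-trivial, so $-F_0|_A$ is ample by \eqref{e-F} and Lemma \ref{l-pol}(3). Let $s$ be the canonical section of a Cartier multiple of $F_0$. For a suitable metric, $\log|s|^2$ is strictly psh near $A$, with poles along $Y_0$. It induces a barrier for $Y_n$ near $\Gamma$. By Claim \ref{c-zero} and Proposition \ref{p-small}, there is a contraction $W_n\to Z$ of $\Gamma$, with $Z$ normal.

The morphism $V\to Z$ contracts exactly the curves over $Y$ on which the pullback of $\alpha$ vanishes. The fibers of $V\to X$ are connected Moishezon spaces all of whose curves are of this kind, so they are contracted to points. As $X$ is normal, $X\bir Z$ is a morphism. It contracts exactly the members of $\mcR$, its fibers have dimension at most $1$, and $-L$ is ample on them. This is the required divisorial contraction.
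\end{proof}

\section{Proofs of the main theorems}

Throughout this section $(X,B)$ is as in Theorem \ref{t-main}, $L=K_X+B$ and $D=D(X,B)$. We first show that minimality can be tested on curves. For K\"ahler $3$-folds, compare \cite[Corollary 4.2]{HP16}.

\begin{proposition}\label{p-nef}
If $L\cdot C\geq0$ for all curves $C\subset X$, then $(X,B)$ is minimal.
\end{proposition}

\begin{proof}
Let $T$ be a closed positive current of bidimension $(1,1)$ on a compact variety $Y$, with no mass on proper analytic subsets. Let $\psi$ be smooth outside a proper analytic subset $A$ and tend to $-\infty$ along $A$. Let $\eta$ be a smooth form with $\eta+\ddb\psi\geq0$ outside $A$.

Choose a smooth convex function $\chi$ which is constant near $-\infty$ and has derivative $1$ on $[0,\infty)$. Then
\[0=\int T\wedge\ddb\chi(\psi+k)\geq\int\chi'(\psi+k)\,T\wedge\ddb\psi.\]
Adding $\int\chi'(\psi+k)\,T\wedge\eta$ and letting $k\to\infty$, we get
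\[0\leq\int_{Y\setminus A}T\wedge(\eta+\ddb\psi)\leq\int T\wedge\eta.\]

This has two consequences. First, by \eqref{e-psi}, $T$ has finite mass on a resolution of $Y$. So it lifts to a closed positive current there, by the Skoda--El Mir theorem \cite[III.2.3]{Dem12}. Second, if $Y$ is smooth, Demailly's regularization shows that $\alpha\cdot T\geq0$ for every pseudo-effective class $\alpha$.

Now let $T$ be any closed positive current of bidimension $(1,1)$ on $X$. By the Skoda--El Mir theorem, $T$ is a countable sum of closed positive currents $T_Y$, where $Y$ is $X$, a surface or a curve, and $T_Y$ is carried by $Y$ and has no mass on its proper analytic subsets. It suffices to show that $L\cdot T_Y\geq0$. This is our assumption if $Y$ is a curve, and it follows from the above if $Y=X$.

Let $Y=S$ be a surface, and lift $T_S$ to $\hat S$. If $\hat S$ is projective, then $\nu^*L$ is nef. If $\hat S$ is K\"ahler and not projective, then $K_{\hat S}$ is effective, so $\nu^*L$ is pseudo-effective by Lemma \ref{l-surf}(1). In both cases $L\cdot T_S\geq0$.

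If $\hat S$ is not K\"ahler, the intersection form is negative definite on real $(1,1)$-classes in de Rham cohomology \cite[Chapter IV]{BHPV04}. Taking $\alpha=[T_S]$ above gives $[T_S]^2\geq0$. So $T_S$ is exact and $L\cdot T_S=0$.
\end{proof}

\begin{proposition}\label{p-exist}
Suppose that $L$ is negative on some curve, and that no non-zero effective real $1$-cycle on $D$ has class zero in $N_1(D)$. Then there is an extremal family.
\end{proposition}

\begin{proof}
Assume that there is none. An $L$-negative curve not contained in $D$ is by itself an extremal family, so all $L$-negative curves lie in $D$. Let $\Gamma_1,\dots,\Gamma_r$ be the $L$-negative curves in the singular locus of $D$.

\begin{claim}\label{c-dec}
Every curve $C\subset D$ is equivalent in $N_1(D)$ to $Z+\sum r_j\Gamma_j$, where $r_j\geq0$ and $Z$ is an effective real $1$-cycle with $L\cdot Z\geq0$.
\end{claim}

\begin{proof}
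We may assume that $L\cdot C<0$. Let $S$ be a component of $D$ containing $C$. We write $L$ also for $\nu^*L$, and $C$ also for a curve on $\hat S$ dominating $C$.

For a class $z$ on $\hat S$, let $z^*$ be its projection to the orthogonal complement of the $\nu$-exceptional curves. This projection preserves effective classes, big classes, and nef classes. Let $\mathcal K$ be the closed strictly convex cone $\{z\in\NE(\hat S):z=z^*\}$. Apply Lemma \ref{l-surf}(3) with $H$ a small multiple of the projection of an ample class. It shows that every $L$-negative extremal ray $R$ of $\mathcal K$ is spanned by $\Gamma^*$ for some curve $\Gamma$.

If no such $\Gamma$ maps onto one of the $\Gamma_j$, then the images of these curves form an extremal family. We have excluded this. Hence
\begin{equation}\label{e-K}
\mathcal K=\mathcal K_{L\geq0}+\sum\R^+\Gamma^*,
\end{equation}
where $\Gamma$ runs over the finitely many curves of $\hat S$ mapping onto some $\Gamma_j$. We must decompose $C^*$ as in \eqref{e-K} so that the first term $Z$ is effective, and not merely pseudo-effective.

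If $(C^*)^2<0$, then $C^*$ spans an extremal ray of $\mathcal K$, and $Z=0$. If $(C^*)^2=0$, then $C^*$ is nef and $C^*\cdot Z=0$. By the Hodge index theorem the positive part of $Z$ is a multiple of $C^*$, so $Z$ is effective.

Let $(C^*)^2>0$. If there is a big class $A=A^*$ with $L\cdot A>0$, apply \eqref{e-K} to $C^*-\delta A$ for $0<\delta\ll1$, with first term $Z'$. Then $Z=Z'+\delta A$ is big, hence effective.

Otherwise $-L$ is nef and $L\cdot Z=0$. If the positive part of $Z$ is non-zero, then it is a multiple of $-L$, and $L^2=0$. By Lemma \ref{l-surf}(1) we then have $a>0$ and $aK_{\hat S}\cdot(-L)=P\cdot L\leq0$. So this positive part is effective by Lemma \ref{l-iso}, and hence so is $Z$.
\end{proof}

Discard some of the $\Gamma_j$, so that the remaining ones form a minimal set for which Claim \ref{c-dec} holds. This set is not empty; say it contains $\Gamma_1$. Let $\mathcal Z$ be the set of effective cycles of the form $Z+\sum_{j\neq1}r_j\Gamma_j$, with $Z$ and $r_j$ as in the claim. By minimality, $\Gamma_1$ is not equivalent to a member of $\mathcal Z$. Let $\mcR$ be the set of curves in $D$ whose class is a positive multiple of $[\Gamma_1]$.

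Suppose that $\sum a_iC_i\equiv s\Gamma_1$ in $N_1(D)$, with $a_i>0$ and $s\geq0$. Write $C_i\equiv t_i\Gamma_1+Z_i$ with $t_i\geq0$ and $Z_i\in\mathcal Z$, and set $t=\sum a_it_i$. Then
\[(t-s)\Gamma_1+\sum a_iZ_i\equiv0.\]
Minimality gives $t\geq s$. So this cycle is effective, and by hypothesis it is zero. Thus all $Z_i$ vanish. As $[C_i]\neq0$, all $C_i$ belong to $\mcR$. Hence $\mcR$ is an extremal family, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
By Lemma \ref{l-N}, each $(X_i,B_i)$ satisfies the hypotheses of the theorem, and $D(X_{i+1},B_{i+1})$ lies in the strict transform of $D(X_i,B_i)$. By Lemma \ref{l-surf}(2), a divisorial step contracts a component of $D(X_i,B_i)$. So there are only finitely many divisorial steps, and the sequence is finite by Theorem \ref{t-term}.

If it cannot be continued, then $X_n$ has no extremal family by Theorem \ref{t-cont}. By Propositions \ref{p-nef} and \ref{p-exist}, either $(X_n,B_n)$ is minimal, or a non-zero effective real $1$-cycle vanishes in $N_1(D(X_n,B_n))$. The relations defining this space are rational, so the cycle may be taken to be integral. Its homology class is zero.
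\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main2}]
Suppose that $L$ is negative on some curve $C$. By Theorem \ref{t-main} and Proposition \ref{p-nef}, it is enough to construct one step $X\bir X^+$ such that $D(X^+,B^+)$ is numerically projective.

If $C\not\subset D$, let $\mcR=\{C\}$ and let $\beta$ be a polarization on $D$. If $C\subset D$, let $R$ and $\beta$ be given by Theorem \ref{t-cone} for $Y=D$ and $\alpha=0$, and let $\mcR$ be the set of curves in $D$ with class in $R$. In both cases $\mcR$ is an extremal family. Let $f:X\to Z$ be its contraction.

The class $\beta$ satisfies the hypotheses of Lemma \ref{l-desc}(2), by Lemma \ref{l-pol}(2) in the first case and by Theorem \ref{t-cone}(2) in the second. So $(f^+)^{-1}(f(D))$ is numerically projective. It contains $D(X^+,B^+)$ by Lemma \ref{l-N}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
In each case we show that $D$ is numerically projective. Case (i) is clear.

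In case (ii), Stokes' theorem shows that $\ddb\,\nu^*\omega=0$ on $\hat S$ for each component $S$ of $D$. By the $\partial\bar\partial$-lemma on $\hat S$, the function $C\mapsto\int_C\omega$ respects numerical equivalence. So it is a polarization.

In case (iii), consider the convex set of classes in $N_1(D)$ of effective real $1$-cycles of volume $1$. If $0$ were in its closure, a weak limit of such cycles would be a non-zero exact positive current supported on $D$. So this set can be separated from $0$ by a linear function, which is a polarization.
\end{proof}

We end with two examples. The first shows that alternative (2) of Theorem \ref{t-main} cannot be removed.

\begin{example}\label{e-hironaka}
We use Hironaka's construction \cite[Appendix B, Example 3.4.1]{Har77}. Let $Y$ be a smooth projective $3$-fold with $K_Y$ ample. Let $C_1,C_2\subset Y$ be smooth curves of positive genus meeting transversally at two points. Let $\pi:X\to Y$ blow up the two curves successively, in opposite orders near the two points. Then $K_X=\pi^*K_Y+E_1+E_2$ is big.

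The general fibers $\ell_i$ of $E_i\to C_i$ satisfy $K_X\cdot\ell_i=-1$. Each $E_i$ has one reducible fiber, and these give relations $\ell_1\equiv\ell_2+z_1$ and $\ell_2\equiv\ell_1+z_2$, where the $z_i\subset E_i$ are curves with $K_X\cdot z_i=0$.

A $K_X$-negative contraction would contract a rational curve, necessarily an irreducible fiber of some $E_i$. It would then contract $z_i$, which is impossible. So the MMP stops at $X$, which is not minimal. The cycle in Theorem \ref{t-main}(2) is $z_1+z_2$.
\end{example}

The second example shows that in Theorem \ref{t-main2} one cannot ask for $K_{X_n}+B_n$ to be nef in the metric sense, that is, to have smooth metrics with curvature $\geq-\ve\omega$ for all $\ve>0$.

\begin{example}
Let $Y$ be the blow up at one point of a smooth surface with ample canonical class, and let $E$ be the exceptional curve. Let $A$ be an ample line bundle on $Y$. Let $X$ be the quotient of the complement of the zero section of $A$ by multiplication by $2$. Then $g:X\to Y$ is an elliptic bundle, and $K_X=g^*K_Y$ is pseudo-effective.

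A curve in $X$ dominating a curve $C\subset Y$ would force $A\cdot C=0$. So the only curves in $X$ are the fibers of $g$. Thus $D(X,0)$ is empty, $X$ is minimal, and the MMP has no steps. However, $-K_X$ restricts to a non-zero effective divisor on the Hopf surface $g^{-1}(E)$. So $K_X$ is not nef in the metric sense.
\end{example}

\end{document}
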